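\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\title[Deformations of $\mathbb Q$-homology planes]
{On deformations of $\mathbb Q$-homology planes of log general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Bk}{Bk}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\divi}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{say}[thm]{}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We determine the deformations of smooth $\mathbb Q$-homology planes of
log general type, apart from those whose boundary has one of finitely
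many weighted graphs. Outside this bounded range, such a surface is
infinitesimally rigid unless it belongs to one explicit series. The
members of that series vary with an elliptic curve and have exactly one
modulus. Thus the rigidity predicted by Flenner and Zaidenberg is false,
and we find every exception to it with at least $29$ boundary components.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

A smooth complex algebraic surface $U$ is a {\em $\mathbb Q$-homology
plane} if $H_i(U,\mathbb Q)=0$ for $i>0$. Those which are not of log
general type are well understood, and they occur in families of
arbitrarily large dimension (see \cite{fz} and \cite{miyanishi}). Flenner
and Zaidenberg developed the deformation theory of these surfaces in
\cite{fz}, and predicted the opposite behavior in the remaining case.

\begin{conj}[Rigidity conjecture]\label{conj1.1}
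Let $(X,D)$ be the minimal log smooth completion of a $\mathbb Q$-homology
plane of log general type. Then $(X,D)$ is rigid and unobstructed, that
is,
\[
H^1(X,T_X(-\log D))=0\quad\text{and}\quad H^2(X,T_X(-\log D))=0.
\]
\end{conj}

The closest earlier work is due to Pe{\l}ka \cite{pelka}. He classified
the surfaces with $\kappa(K_X+\frac12D)=-\infty$ and proved Conjecture
\ref{conj1.1} for them. Palka's negativity conjecture \cite{palka}
asserts that this hypothesis always holds.

The present paper concerns the space $H^1(X,T_X(-\log D))$ of first order
deformations. We make no assumption on $K_X+\frac12D$. In order to state
the result, we first introduce the surfaces that move.

Let $E$ be an elliptic curve and let $\eta\in E$ have order two. The group
$G=(\mathbb Z/2)^2$ acts on $E\times\mathbb P^1$ through
\begin{equation}\label{eq1.1}
(z,s)\mapsto(-z,-s),\qquad (z,s)\mapsto(\eta-z,1/s).
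\end{equation}
We put
\[
V(E,\eta):=\bigl((E\setminus\{0,\eta\})\times
(\mathbb P^1\setminus\{0,\infty,1,-1\})\bigr)/G.
\]
A pair $(a,b)$ of positive integers is called {\em primitive} if
$a\equiv b \pmod 2$ and $\gcd(a,(a+b)/2)=1$. For such a pair, we obtain a
surface $U_{a,b}(E,\eta)$ by adding to $V(E,\eta)$ one curve $\mathbb C^*$.
It corresponds to the monomial valuation at $(z,s)=(0,0)$ with weights
$(a/2,b/2)$. The details are given in Section \ref{sec3}.

\begin{thm}[Surfaces with moduli]\label{thm1.2}
Let $(a,b)\ne(1,1)$ be primitive. Then $U_{a,b}(E,\eta)$ is a
$\mathbb Q$-homology plane of log general type. Its log canonical volume
is $2-2/(ab)$, and its isomorphism class determines the $j$-invariant of
$E$.
\end{thm}

A {\em bubble} of $(X,D)$ is a $(-1)$-curve $A\not\subset D$ with
$A\cdot D=2$. Our main result is the following converse to Theorem
\ref{thm1.2}.

\begin{thm}[Classification of non-rigid surfaces]\label{thm1.3}
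Let $U$ be a $\mathbb Q$-homology plane of log general type and let
$(X,D)$ be its minimal log smooth completion. Assume that $(X,D)$ has a
bubble or that $D$ has at least $29$ irreducible components. Then
\[
h^1(X,T_X(-\log D))\leq1.
\]
Equality holds if and only if $U\simeq U_{a,b}(E,\eta)$ for some
$(E,\eta)$ and some primitive $(a,b)\ne(1,1)$.
\end{thm}

The proof also gives:

\begin{cor}\label{cor1.4}
There is a finite set $\mathcal G$ of weighted trees with the following
property. Let $(X,D)$ be the minimal log smooth completion of a
$\mathbb Q$-homology plane $U$ of log general type, and assume that the
weighted dual graph of $D$ is not in $\mathcal G$. Then the Kuranishi
space of $(X,D)$ is a smooth curve if $U$ is one of the surfaces in
Theorem \ref{thm1.2}, and is a reduced point otherwise.
\end{cor}

\begin{rem}\label{rem1.5}
The classification is not complete for small boundaries. We do not know
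whether there is a non-rigid pair without bubbles. If there is one, then
its boundary has at most $28$ components.
\end{rem}

Let us explain the idea. The complement of a bubble in $U$ has Euler
number one and carries a nonconstant unit $u$. It follows that $u$ has
only one degenerate fiber over $\mathbb C^*$. This is a refined form, in
our situation, of Suzuki's Euler number formula \cite{suzuki}. A dimension
count shows that a first order deformation forces the zero divisor of
$du/u$ to have nonzero $H^1(\mathcal O)$. We deduce that the fibers of $u$
are elliptic curves with at most two punctures. Then the vanishing
argument in Arakelov's rigidity theorem \cite{arakelov} shows that $u$ is
isotrivial. The operation of cutting a boundary cycle, used in Section
\ref{sec3}, is due to tom Dieck and Petrie \cite{tdp}. The use of the
minimal model program for $K_X+\frac12D$ together with the logarithmic
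Bogomolov--Miyaoka--Yau inequality, in Section \ref{sec5}, follows Palka
\cite{palka} and Pe{\l}ka \cite{pelka}.

The paper is organized as follows. Section \ref{sec2} contains the facts
on open surfaces that we need. We prove Theorem \ref{thm1.2} in Section
\ref{sec3}. Section \ref{sec4}, which is the main part, treats pairs with
a bubble. In Section \ref{sec5}, we bound the non-rigid pairs without
bubbles and prove Theorem \ref{thm1.3} and Corollary \ref{cor1.4}. Section
\ref{sec6} has some comments on related conjectures.

We work over $\mathbb C$. The topological Euler number is denoted by $e$.
For singularities of pairs and the Kawamata--Viehweg vanishing theorem, we
refer to \cite{km}.

\section{Preliminaries}\label{sec2}

Let $\Delta$ be a connected simple normal crossing divisor on a smooth
projective surface $X$. The {\em branching number} of a component $B$ of
$\Delta$ is $\beta_\Delta(B):=B\cdot(\Delta-B)$. We call $B$ a {\em tip}
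if $\beta_\Delta(B)=1$.

\begin{defn}[Twigs and barks]\label{def2.1}
A {\em twig} of $\Delta$ is a maximal chain $T=T_1+\cdots+T_r$ of rational
components such that $T_1$ is a tip and $\beta_\Delta(T_i)=2$ for $i\geq2$.
All the twigs that we use satisfy $T_i^2\leq-2$ and are attached to a
component of branching number at least three.

Let $d(T)$ be the determinant of $(-T_i\cdot T_k)$, with $d(0)=1$. The
entries of the inverse matrix are
\begin{equation}\label{eq2.1}
g_{ik}=g_{ki}=
\frac{d(T_1+\cdots+T_{i-1})\,d(T_{k+1}+\cdots+T_r)}{d(T)}\qquad(i\leq k).
\end{equation}
We put $T_i^\vee:=\sum_kg_{ik}T_k$, so that
$T_i^\vee\cdot T_k=-\delta_{ik}$. The {\em bark} of $T$ is
$\Bk T:=T_1^\vee$. Its coefficients lie in $(0,1)$, and
$(K_X+\Delta-\Bk T)\cdot T_i=0$ for all $i$. We write $\Bk\Delta$ for the
sum of the barks of all twigs.
\end{defn}

\begin{lem}\label{lem2.2}
Let $B$ be a rational component of $\Delta$ which lies in no twig. Suppose
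that it meets $l_B$ twigs and that $k_B:=\beta_\Delta(B)-l_B\geq1$. Then
\[
(K_X+\Delta-\Bk\Delta)\cdot B\geq k_B-2+\tfrac12l_B\geq\max\{k_B-2,0\}.
\]
\end{lem}

\begin{proof}
The left hand side is $k_B+l_B-2-\sum_T1/d(T)$, where $T$ runs over the
twigs meeting $B$, and $d(T)\geq2$. If $k_B=1$, then $l_B\geq2$, since
otherwise $B$ would lie in a twig.
\end{proof}

We will use the following known results.

\begin{thm}\label{thm2.3}
Let $(X,D)$ be a log smooth completion of a smooth surface $U$.
\begin{itemize}
\item[(1)] $U$ is a $\mathbb Q$-homology plane if and only if $X$ is
rational and $D$ is a tree of rational curves whose components form a
basis of $\Pic(X)\otimes\mathbb Q$. In this case $U$ is affine.
\end{itemize}
Assume that $U$ is a $\mathbb Q$-homology plane of log general type and
that $(X,D)$ is minimal.
\begin{itemize}
\item[(2)] The pair $(X,D)$ is determined by $U$, and every component $B$
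of $D$ with $\beta_D(B)\leq2$ satisfies $B^2\leq-2$.
\item[(3)] $U$ contains no curve isomorphic to $\mathbb A^1$.
\item[(4)] $P:=K_X+D-\Bk D$ is nef and big, and $P^2\leq3$.
\item[(5)] If $\kappa(K_X+\frac12D)=-\infty$, then
$H^1(X,T_X(-\log D))=0$.
\end{itemize}
\end{thm}

For (1), see \cite[Section 2]{fujita} and \cite{gp}. For (2), see
\cite[Lemma 2.1]{pelka} and its proof. For (3), see \cite{mt} and
\cite{gm}. The nefness in (4) follows from (3) by the theory of peeling
(see \cite[Section 6]{fujita} and \cite[Chapter 2]{miyanishi}), and
$P^2\leq3e(U)$ is the inequality of \cite{kns}. Finally, (5) is Pe{\l}ka's
theorem (see \cite[Theorems 1.3 and 1.6]{pelka}).

\section{Surfaces with moduli}\label{sec3}

In this section, we construct $U_{a,b}(E,\eta)$ and prove Theorem
\ref{thm1.2}.

\begin{say}\label{say3.1}
We put $\overline V:=(E\times\mathbb P^1)/G$. Let $H$, $\Phi$, and $\Psi$
be the images of
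\[
\{0,\eta\}\times\mathbb P^1,\qquad E\times\{0,\infty\},\qquad
E\times\{1,-1\},
\]
respectively. They are smooth rational curves, and the complement of their
union is $V(E,\eta)$.

The product of the two involutions in \eqref{eq1.1} acts on $E$ by
translation, so it has no fixed points. The first involution fixes
$E[2]\times\{0,\infty\}$ and the second fixes $\{2z=\eta\}\times\{1,-1\}$.
Hence $\overline V$ has eight singular points, all of type $A_1$. Four of
them lie on $\Phi$ and four on $\Psi$. The curves $\Phi$ and $\Psi$ are
disjoint. The curve $H$ meets $\Psi$ transversally at one smooth point,
and it meets $\Phi$ at two singular points. The latter two points are
exchanged by the automorphism $(z,s)\mapsto(z+\eta,s)$.

The projection to $E/G\simeq\mathbb P^1$ shows that $\overline V$ is
rational. It has Picard number two. Since the quotient map is \'etale in
codimension one, the pair $(\overline V,H+\Phi+\Psi)$ is log canonical,
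and
\[
H^2=\Phi^2=0,\qquad H\cdot\Phi=1,\qquad
\Phi\equiv\Psi\equiv-K_{\overline V}.
\]
In particular, $P_0:=K_{\overline V}+H+\Phi+\Psi\equiv H+\Phi$ is ample.

Near the image of $(0,0)$, the pair is analytically toric. Its cone is the
positive quadrant in the lattice $\mathbb Z^2+\mathbb Z(\frac12,\frac12)$,
with $H=\{z=0\}$ and $\Phi=\{s=0\}$. The primitive lattice vectors in the
interior of the cone are the vectors $(a/2,b/2)$ with $(a,b)$ primitive.
Let $\pi\colon\overline X\to\overline V$ be the weighted blow-up which
extracts the corresponding divisor $A$. We use the same letters for strict
transforms, and define
\[
\overline D:=H+\Phi+\Psi,\qquad
U_{a,b}(E,\eta):=\overline X\setminus\overline D.
\]
All singular points of $\overline X$ lie on $\overline D$, so this surface
is smooth. Let $X\to\overline X$ be the minimal resolution and let $D$ be
the reduced preimage of $\overline D$.
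\end{say}

\begin{lem}\label{lem3.2}
For every primitive $(a,b)$, the surface $U_{a,b}(E,\eta)$ is a
$\mathbb Q$-homology plane of log canonical volume $2-2/(ab)$. In
particular, it is of log general type if and only if $(a,b)\ne(1,1)$.
\end{lem}\begin{proof}
We have $\pi^*H=H+\frac a2A$ and $\pi^*\Phi=\Phi+\frac b2A\equiv\Psi$.
Therefore $H$, $\Phi$, and $\Psi$ form a basis of
$\Pic(\overline X)\otimes\mathbb Q$. The blow-up separates $H$ and $\Phi$
at one of their two common points, so $D$ is a tree of rational curves. By
Theorem \ref{thm2.3} (1), we obtain a $\mathbb Q$-homology plane.

The two new cones have indices $b$ and $a$. Thus
\[
A\cdot H=\frac1b,\qquad A\cdot\Phi=\frac1a,\qquad A^2=-\frac2{ab}.
\]
The pair $(\overline X,\overline D)$ is log canonical, and
\[
K_{\overline X}+\overline D=\pi^*P_0-A\equiv
H+\Phi+\Bigl(\frac{a+b}2-1\Bigr)A.
\]
The right hand side is effective. Its degrees on $H$, $\Phi$, and $A$ are
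$1-1/b$, $1-1/a$, and $2/(ab)$. Hence it is nef, and its self-intersection
number is $P_0^2+A^2=2-2/(ab)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.2}]
It remains to recover $j(E)$. We first check that $(X,D)$ is minimal. The
curves contracted by $X\to\overline X$ have self-intersection number at
most $-2$. We have $\beta_D(\Psi)=5$ and $\beta_D(\Phi)\in\{3,4\}$. If
$b\geq2$, then $\beta_D(H)=3$. If $b=1$, then $\beta_D(H)=2$ and $a\geq3$.
In this case $H^2=-a/2$ on $\overline X$, and so $H^2=-(a+1)/2\leq-2$ on
$X$. Hence $(X,D)$ is minimal.

By Theorem \ref{thm2.3} (2), the surface determines $(X,D)$. The curve
$\Psi$ is the only component of branching number five, and exactly four of
its neighbors are tips. They meet $\Psi$ at the branch points of the double
cover $E\to\Psi$. These points determine $j(E)$.
\end{proof}

\begin{cor}\label{cor3.3}
If $(a,b)\ne(1,1)$, then $A$ is a bubble of $(X,D)$, and the Kuranishi
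space of $(X,D)$ has positive dimension. In particular,
$H^1(X,T_X(-\log D))\ne0$.
\end{cor}

\begin{proof}
The preimage in $X$ of the center of $\pi$ is a chain containing $A$. It
is a non-minimal resolution of a point of type $A_1$, so it contains a
$(-1)$-curve. This curve can only be $A$, and clearly $A\cdot D=2$. The
construction works in families when $(E,\eta)$ varies. By Theorem
\ref{thm1.2}, this gives a deformation of $(X,D)$ whose nearby fibers are
not all isomorphic. For the deformation theory of pairs, see
\cite{kawamata} and \cite{fz}.
\end{proof}

\section{Surfaces with a bubble}\label{sec4}

The purpose of this section is to prove:

\begin{thm}\label{thm4.1}
Let $(X,D)$ be the minimal log smooth completion of a $\mathbb Q$-homology
plane $U$ of log general type. Assume that $(X,D)$ has a bubble $A$ and
that $H^1(X,T_X(-\log D))\ne0$. Then $h^1(X,T_X(-\log D))=1$, and $U$ is
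one of the surfaces in Theorem \ref{thm1.2}.
\end{thm}

We begin by fixing the notation for this section.

\begin{say}\label{say4.2}
By Theorem \ref{thm2.3} (3), the curve $A$ meets $D$ transversally at two
distinct smooth points. Thus $\Delta:=D+A$ is a simple normal crossing
divisor. Its dual graph has exactly one cycle, and $A$ lies on it. We have
$e(X\setminus\Delta)=1$. We put
\[
\Theta:=T_X(-\log\Delta),\qquad L:=K_X+\Delta,\qquad Q:=L-\Bk\Delta.
\]
Since $T_X(-\log D)/\Theta\simeq\mathcal O_A(-1)$, we have
$H^1(\Theta)\simeq H^1(T_X(-\log D))$.

Every twig of $\Delta$ is contained in a twig of $D$. The divisor
$Q-P=\Bk D+A-\Bk\Delta$ is numerically trivial on the twigs of $\Delta$,
and its negative part is supported on them. Since they are negative
definite, $Q-P$ is effective. By Lemma \ref{lem2.2}, $Q$ is nonnegative on
the components of $\Delta$. Hence $Q$ is nef and big, and
$L=\lceil Q\rceil$.

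Up to a scalar, there is exactly one linear relation among the components
of $\Delta$ in $\Pic(X)\otimes\mathbb Q$. It gives a nonconstant unit $u$
on $X\setminus\Delta$. The coefficients of $\divi(u)$ along a twig are
positive multiples of the coefficient along the component to which the
twig is attached. Hence $u$ has no base point on a twig, and it maps each
twig to a point of $\mathbb P^1$.

We resolve the base points of $u$ by blowing up nodes of the boundary, and
we keep the notation $(X,\Delta)$ for the resulting pair. The objects
$\Theta$, $L$, and $Q$ are replaced by their pull-backs, and the twigs do
not change. Now $u\colon X\to\mathbb P^1$ is a morphism. Since there is
only one relation, exactly two fibers of its Stein factorization are
contained in $\Delta$. Therefore, after taking a root of $u$, we may assume
that $u$ has connected fibers and that only the fibers over $0$ and
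$\infty$ are contained in $\Delta$.

We write $F_c$ for the fiber over $c$ and $F$ for a general fiber. Let $g$
be the genus of $F$ and put $h:=\Delta\cdot F\geq1$. The components of
$\Delta$ which lie in fibers over $\mathbb C^*$ are disjoint from $A$ and
from the above blow-ups. So Theorem \ref{thm2.3} (2) applies to them.

We consider $\sigma:=du/u\in H^0(X,\Omega^1_X(\log\Delta))$. It has no
zeros on $F_0\cup F_\infty$. The divisorial part of its zero scheme is
\[
Z=\sum_{c\in\mathbb C^*}(F_c-C_c),
\]
where $C_c$ is the reduced sum of the components of $F_c$ not contained in
$\Delta$. Let $W$ be the finite zero scheme of $\sigma$ regarded as a
section of $\Omega^1_X(\log\Delta)(-Z)$. By computing the second Chern
class of this bundle, we obtain
\begin{equation}\label{eq4.1}
\operatorname{length}W+Z\cdot(L-Z)=e(X\setminus\Delta)=1.
\end{equation}
\end{say}

\begin{lem}\label{lem4.3}
We have $h^1(\Theta)\leq h^0(K_X+Z)=h^1(\mathcal O_Z)$.
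\end{lem}

\begin{proof}
The Riemann--Roch formula gives
\[
\chi(\mathcal O_X)-\chi(\Theta)+\chi(-L)=c_2(\Theta)=1.
\]
By the Kawamata--Viehweg vanishing theorem, it follows that
$\chi(\Theta)=h^0(K_X+L)$. A surface of log general type has a finite
automorphism group (see \cite[Chapter 11]{iitaka}), so $H^0(\Theta)=0$. By
Serre duality,
\[
h^0(\Omega^1_X(\log\Delta)\otimes\mathcal O_X(K_X))
=h^0(K_X+L)+h^1(\Theta).
\]
Therefore the kernel of
\[
\sigma\wedge\colon H^0(\Omega^1_X(\log\Delta)\otimes\mathcal O_X(K_X))
\to H^0(K_X+L)
\]
has dimension at least $h^1(\Theta)$. This kernel is $H^0(K_X+Z)$. It is
dual to $H^1(\mathcal O_Z)$ because $X$ is rational.
\end{proof}

The next lemma shows that $u$ degenerates only once over $\mathbb C^*$.

\begin{lem}\label{lem4.4}
If $Z\ne0$, then $Z$ is connected, $W$ is empty, and $Z\cdot(L-Z)=1$.
\end{lem}

\begin{proof}
Let $Y$ be a connected component of $Z$, taken with its multiplicities. By
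\eqref{eq4.1}, it suffices to show that the integer $Y\cdot(L-Y)$ is
positive.

For a component $T_i$ of a twig, we put $c_i:=-Y\cdot T_i$. Either $T_i$
is disjoint from $Y$, or it is contained in $Y$ and $c_i=C_c\cdot T_i$ for
some $c$. In any case, $c_i$ is a nonnegative integer. We write $Y=Y'+Y''$
with $Y'':=\sum_T\sum_ic_iT_i^\vee$. Then $Y'$ is orthogonal to all
components of twigs and is supported in one fiber. We obtain
\[
Y\cdot(L-Y)=Q\cdot Y'-(Y')^2
+\sum_T\sum_ic_i\Bigl(\sum_kc_kg_{ik}-g_{1i}\Bigr).
\]
Here $Q\cdot Y'=Q\cdot Y\geq0$ and $(Y')^2\leq0$. By \eqref{eq2.1}, we
have $g_{ii}\geq g_{1i}$, with equality only for $i=1$. So the last sum is
also nonnegative.

Suppose that all three terms vanish. Then $Y'$ is a rational multiple of a
fiber, and $Y'=0$ since $Q\cdot F>0$. Thus $Y$ is supported on a single
twig $T$, and $(c_1,\ldots,c_r)=(1,0,\ldots,0)$. This means that
$Y=\Bk T$, which is not integral. This is a contradiction.
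\end{proof}

We now determine the degenerate fiber.

\begin{prop}\label{prop4.5}
Assume that $H^1(\Theta)\ne0$, and rescale $u$ so that
$\Supp Z\subset F_1$. We put $C:=C_1$ and $\Delta':=\Delta+C$. Then
$\Delta'$ is a simple normal crossing divisor, $g=1$, and
$h^1(\Theta)=1$. Moreover, one of the following holds.
\begin{itemize}
\item[(I)] $h=2$ and $F_1=2C$, where $C$ is a smooth elliptic curve.
\item[(II)] $h=1$, and $C$ is a $(-1)$-curve lying on a cycle of rational
curves in $F_1$.
\end{itemize}
In both cases, $(K_X+\Delta')\cdot B\geq0$ for every component $B$ of
$F_1$.
\end{prop}

\begin{proof}
By Lemmas \ref{lem4.3} and \ref{lem4.4}, $Z=F_1-C$ is connected, $W$ is
empty, and
\begin{equation}\label{eq4.2}
1\leq h^1(\Theta)\leq h^1(\mathcal O_Z)=h^0(K_X+Z)\leq h^0(K_X+F)=g.
\end{equation}
For a component $B$ of $F_1$, let $m_B$ denote its multiplicity. We divide
the proof into four steps.

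\begin{step}\label{step1}
In this step, we rewrite the equality $Z\cdot(L-Z)=1$.

Let $x\in C$ and let $f=f_1\cdots f_r$ be a local equation of $C$ at $x$,
factored into branches. Up to a unit, the section $\sigma$ of
$\Omega^1_X(\log\Delta)(-Z)$ is
\[
f\,\frac{du}{u-1}=\sum_jm_j\frac f{f_j}\,df_j+f\alpha,
\]
where $m_j>0$ and $\alpha$ is a local section of $\Omega_X^1(\log\Delta)$.
It does not vanish at $x$. Hence $r=1$, and $df$ is nonzero at $x$ as a
logarithmic form. Thus $C$ is smooth and $\Delta'$ has simple normal
crossings. For a component $B$ of $C$, we put
\[
e_B:=(K_X+\Delta')\cdot B=-e(B\setminus\Delta).
\]
It is nonnegative by Theorem \ref{thm2.3} (1) and (3).

Let $\Gamma$ be a connected component of the union of the curves of
$\Delta$ contained in $F_1$. It is a tree. We put
\[
r_\Gamma:=\Gamma\cdot(\Delta'-\Gamma),\qquad
w_\Gamma:=\sum_{B\subset\Gamma}m_B(K_X+\Delta')\cdot B.
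\]
Since $\Delta$ is connected, $\Gamma$ meets a horizontal component of
$\Delta$. Since $F_1$ is connected, $\Gamma$ meets $C$. Hence
$r_\Gamma\geq2$. It follows that a twig of $\Delta'$ whose tip is in
$\Gamma$ lies in $\Gamma$ and is disjoint from $\Delta'-\Gamma$. Its
components are orthogonal to $\sum_{B\subset\Gamma}m_BB$, so subtracting
the barks of these twigs does not change $w_\Gamma$.

Let $\sum'$ denote the sum over the components of $\Gamma$ lying in no
twig of $\Delta'$, and take $k_B$ and $l_B$ with respect to $\Delta'$.
Since $\Gamma$ is a tree, $\sum'(k_B-2)=r_\Gamma-2$. By Lemma
\ref{lem2.2},
\begin{equation}\label{eq4.3}
w_\Gamma\geq{\sum}'m_B\bigl(k_B-2+\tfrac12l_B\bigr)
\geq{\sum}'\max\{k_B-2,0\}\geq r_\Gamma-2\geq0.
\end{equation}
If $w_\Gamma=r_\Gamma-2$, then every $k_B$ is at least two, every $l_B$ is
zero, and $m_B=1$ whenever $k_B\geq3$.

Since $L-Z=K_X+\Delta'-F_1$, Lemma \ref{lem4.4} says that
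\[
\sum_\Gamma w_\Gamma+\sum_{B\subset C}(m_B-1)e_B=1.
\]
We therefore have two cases.
\begin{itemize}
\item[(i)] Every $w_\Gamma$ is zero, and some $B\subset C$ has $m_B=2$ and
$e_B=1$.
\item[(ii)] $\sum_\Gamma w_\Gamma=1$, and $e_B=0$ for every $B\subset C$
with $m_B\geq2$.
\end{itemize}
\end{step}

\begin{step}\label{step2}
In this step, we show that (i) implies (I).

By \eqref{eq4.3}, every $\Gamma$ is a chain of curves of branching number
two, and it meets $C$ exactly once. Since $F_1$ is connected and $C$ is
smooth, $C$ is irreducible. Hence
\[
2g-2+h=(K_X+\Delta')\cdot F_1=2.
\]
By \eqref{eq4.2}, we get $g=1$ and $h=2$. Each point of $C\cap\Delta$
contributes at least one to $h$, either directly or through its own chain
$\Gamma$. Since $e_C=1$, it follows that $C$ is an elliptic curve meeting
$\Delta$ once.

Thus every $\Gamma$ is contracted on the relatively minimal model of the
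elliptic fibration. On the other hand, $\Gamma$ contains no $(-1)$-curve
by Theorem \ref{thm2.3} (2). Hence there is no $\Gamma$, and $F_1=2C$.
\end{step}

\begin{step}\label{step3}
In this step, we assume (ii) and prove that $\Supp Z=\Supp F_1$.

Suppose not. Then $\Supp Z$ meets the rest of $F_1$ transversally at
$\nu\geq1$ points, which lie on components of $C$ of multiplicity one.
Since the components of $C$ are disjoint, $\Supp Z$ contains some
$\Gamma$.

At each of these $\nu$ points, we choose a local equation $y$ of $\Supp Z$
and take the circle $|y|=\varepsilon$ on $C$. Near this circle, $y$ and
$t:=u-1$ are coordinates. We cut $\{|t|<\delta\}$ along the loci
$|y|=\varepsilon$ and keep the part containing $Z$. Along each cut, we
attach the product of the disc $\{\varepsilon\leq|y|\leq\infty\}$ with the
$t$-disc. We obtain a smooth complex surface which is proper over the
$t$-disc. Its central fiber is
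\[
\widehat F=\sum_{B\subset\Supp Z}m_BB+B_1+\cdots+B_\nu,
\]
where each $B_i$ is a smooth rational curve meeting the other components
once. This fiber is connected and has a reduced component, so all fibers
are connected.

Let $\widehat g$ be their genus, and let $\widehat h$ be the degree on a
fiber of the remaining horizontal part of $\Delta$. We have
$\widehat h\geq1$ because $\Supp Z$ contains some $\Gamma$. By adjunction
and (ii),
\[
2\widehat g-2+\widehat h
=\sum_{B\subset\Supp Z}m_B(K_X+\Delta')\cdot B-\nu=1-\nu.
\]
Hence $\widehat g=0$, and so $H^1(\mathcal O_{\widehat F})=0$. Since
$Z\leq\widehat F$, we obtain $H^1(\mathcal O_Z)=0$. This contradicts
\eqref{eq4.2}.
\end{step}

\begin{step}\label{step4}
In this step, we show that (ii) implies (II).

By Step \ref{step3}, every component of $C$ has multiplicity at least two.
So it is a rational curve meeting $\Delta$ twice. We have $2g-2+h=1$, and
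hence $g=h=1$ by \eqref{eq4.2}. It follows that there is exactly one
$\Gamma$, and that $C$ does not meet the horizontal part of $\Delta$.
Since $r_\Gamma\leq3$ by \eqref{eq4.3}, the curve $C$ is irreducible and
$r_\Gamma=3$.

Thus $w_\Gamma=r_\Gamma-2$. Therefore $\Gamma$ has one component $B_0$ of
branching number three, we have $m_{B_0}=1$, and all its other components
have branching number two. The curves $B_0$ and $C$ lie on a cycle in
$F_1$, along which the multiplicities are not constant. We take a
component of this cycle which has maximal multiplicity and has a neighbor
of smaller multiplicity. It is different from $B_0$. Since it has degree
zero against $F_1$, it is a $(-1)$-curve. By Theorem \ref{thm2.3} (2), it
must be $C$.
\end{step}
In both cases $g=1$, so $h^1(\Theta)=1$ by \eqref{eq4.2}. The last
assertion follows from the above descriptions of $F_1$.
\end{proof}

We are ready to prove Theorem \ref{thm4.1}.

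\begin{proof}[Proof of Theorem \ref{thm4.1}]
By Proposition \ref{prop4.5}, we only have to identify $U$. The form
$\sigma$ has no zeros over $\mathbb P^1\setminus\{0,1,\infty\}$. Over this
open set, $(X,\Delta)$ is therefore a smooth family of curves of genus one
with $h$ punctures.

\setcounter{step}{0}
\begin{step}
In this step, we prove that this family is isotrivial.

We put
\[
R:=L-Z=K_X+\Delta'-u^*(K_{\mathbb P^1}+[0]+[1]+[\infty]).
\]
Since $W$ is empty, we have an exact sequence
\[
0\to\mathcal O_X(-R)\to\Theta\to\mathcal O_X(-Z)\to0.
\]
In Case (I), $Z=C$ is reduced and connected, so $H^1(-Z)=0$. In Case (II),
the same vanishing follows from
\[
0\to\mathcal O_X(-F_1)\to\mathcal O_X(-Z)\to\mathcal O_C(-1)\to0.
\]
Hence $H^1(-R)\ne0$ in both cases.

Let $B^\sharp$ be the part of $\Bk\Delta$ lying over $0$ and $\infty$, and
put $N:=R-B^\sharp$. Then $\lceil N\rceil=R$. On the components of $F_0$
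and $F_\infty$, the divisors $N$ and $Q$ have the same degrees. Together
with Proposition \ref{prop4.5}, this shows that $N$ is $u$-nef and
$u$-big. Moreover, $N$ is trivial on the components of $B^\sharp$. Thus
$K_X+\Delta'-B^\sharp$ is the pull-back of the log canonical divisor of
the log canonical model of $(X,\Delta')$ over $\mathbb P^1$.

We take a Galois cover $S\to\mathbb P^1$, branched only over
$\{0,1,\infty\}$, over which the family extends to a family
$(\mathcal C,\Sigma)\to S$ of stable pointed curves. Add to $\Sigma$ the
fibers over $0$, $1$, and $\infty$. The quotient of the resulting pair by
the Galois group is the above relative log canonical model. Therefore, on
a common resolution,
\begin{equation}\label{eq4.4}
N\text{ and }K_{\mathcal C/S}+\Sigma\text{ have the same pull-back}.
\end{equation}
The divisor $K_{\mathcal C/S}+\Sigma$ is nef. Its self-intersection number
is the degree of the ample class $\kappa_1$ of the moduli space of stable
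pointed curves (see \cite[Chapter XIV]{acg}). If the family were not
isotrivial, then $N$ would be nef and big, and the Kawamata--Viehweg
vanishing theorem would give $H^1(-R)=0$. Hence the family is isotrivial.
This excludes Case (II), where the $j$-invariant has a pole at $1$.
\end{step}

\begin{step}
In this step, we prove that $X\setminus\Delta\simeq V(E,\eta)$.

Let $E$ be the general fiber and let $G'$ be the monodromy group of the
family. We may take for $S$ the associated $G'$-cover, so that
$\mathcal C=E\times S$. Since $F_1=2C$, the local monodromy $\tau$ at $1$
is the translation by a point $\eta$ of order two. It exchanges the two
punctures, so we may assume that they are $0$ and $\eta$. Every element of
$G'$ is then of the form $z\mapsto\zeta z$ or $z\mapsto\zeta z+\eta$, with
$\zeta^4=1$.

The relative Kawamata--Viehweg vanishing theorem gives
$R^1u_*\mathcal O_X(K_X+R)=0$. By duality, $u_*\mathcal O_X(-R)=0$ and
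$R^1u_*\mathcal O_X(-R)$ is locally free. So a nonzero class in $H^1(-R)$
has nonzero restriction to a general fiber. Since $R\geq N$,
\eqref{eq4.4} allows us to pull this class back to a $G'$-invariant
element of
\[
H^1(E\times S,\mathrm{pr}_1^*T_E(-[0]-[\eta]))
=H^1(E,T_E(-[0]-[\eta])).
\]
This element is the restriction to a general fiber, so it is nonzero. The
$\tau$-invariant part of the right hand side is
$H^1(E/\tau,T_{E/\tau}(-[0]))$, which is dual to $\mathbb C\,dz^2$. Hence
$\zeta^2=1$ for every element of $G'$.

We have $G'\ne\langle\tau\rangle$, because the rational surface $X$ does
not dominate $E/\tau$. So $G'=(\mathbb Z/2)^2$, and the three local
monodromies are its three involutions. It follows that $S\simeq\mathbb
P^1$, and that the action on $E\times S$ is \eqref{eq1.1} for a suitable
coordinate $s$. Both $X$ and $\overline V$ are smooth and relatively
minimal over $\mathbb C^*$, so they are isomorphic over $\mathbb C^*$.
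Therefore $U\setminus A=X\setminus\Delta\simeq V(E,\eta)$.
\end{step}

\begin{step}
Finally, we identify the curve $A$.

By \ref{say3.1}, the pair $(\overline V,H+\Phi+\Psi)$ is the log canonical
model of $(X,\Delta)$, and $Q$ is the pull-back of $P_0$. Since $A$ lies
on the cycle of $\Delta$ and has branching number two, it has coefficient
one in $\Delta-\Bk\Delta$, and $Q\cdot A=0$. Thus $A$ is an exceptional
log canonical place of $(\overline V,H+\Phi+\Psi)$. In other words, it is
a toric divisor over one of the three crossing points of $H+\Phi+\Psi$.

A toric divisor over $H\cap\Psi$ would disconnect $\Delta$. So $A$ lies
over a point of $H\cap\Phi$. After applying $(z,s)\mapsto(z+\eta,s)$ if
necessary, $A$ is the divisor given by a primitive pair $(a,b)$. The smooth
affine surfaces $U$ and $U_{a,b}(E,\eta)$ have the same function field and
the same prime divisors, so they are isomorphic. By Lemma \ref{lem3.2}, we
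have $(a,b)\ne(1,1)$.
\end{step}
This proves the theorem.
\end{proof}

\section{Surfaces without bubbles}\label{sec5}

In this section, $(X,D)$ is the minimal log smooth completion of a
$\mathbb Q$-homology plane $U$ of log general type. Let $\rho$ be the
number of components of $D$, and put $p:=K_X\cdot(K_X+D)$. We have
$K_X^2=10-\rho$ and $D\cdot(K_X+D)=-2$. Therefore
\begin{equation}\label{eq5.1}
(K_X+D)^2=p-2,\qquad(2K_X+D)^2=3p+8-\rho.
\end{equation}
As observed in \cite[Lemma 4.3]{palka}, we have $p=h^0(2K_X+D)\geq0$.
Indeed, this follows from the Riemann--Roch formula and the
Kawamata--Viehweg vanishing theorem, since $K_X+D=\lceil P\rceil$.

\begin{prop}\label{prop5.1}
Assume that $2K_X+D$ is pseudo-effective and that $(X,D)$ has no bubble.
Then $\rho\leq28-p$. Moreover, there are only finitely many possibilities
for the weighted dual graph of $D$.
\end{prop}

\begin{proof}
We run a $(2K_X+D)$-minimal model program, contracting components of the
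boundary as long as this is possible. Let $(Y,D_Y)$ be the resulting pair.
Then $Y\setminus D_Y=U$.

\setcounter{step}{0}
\begin{step}
In this step, we show that $Y$ has canonical singularities and that
$2K_Y+D_Y$ is nef.

Suppose that an intermediate model $(Y_i,D_i)$ has $Y_i$ canonical, and
let $B\subset D_i$ be the next curve to be contracted. The divisor $D_i$
is connected and is not negative definite, so $B$ meets $D_i-B$. At a
common point, the different has coefficient at least one. Hence
$(K_{Y_i}+D_i)\cdot B\geq-1$, and so $K_{Y_i}\cdot B<1$. Since $K_{Y_i}$
is Cartier, we get $K_{Y_i}\cdot B\leq0$. Thus the next model is again
canonical.

Let $Y'\to Y$ be the minimal resolution. Let $D'$ be the reduced preimage
of $D_Y$ and let $B'$ be its strict transform. Since $(X,D)$ is minimal,
$\mu\colon X\to Y'$ is the minimal log resolution of $(Y',D')$.

Suppose that $2K_Y+D_Y$ is not nef. Then there is a curve
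$A_Y\not\subset D_Y$ with $(2K_Y+D_Y)\cdot A_Y<0$ and $A_Y^2<0$. Its strict
transform $A'$ on $Y'$ is a $(-1)$-curve, and
$A'\cdot B'\leq A_Y\cdot D_Y<2$. The union of $A'$ and the $(-2)$-curves
in $D'-B'$ is negative definite, which forces $A'\cdot(D'-B')\leq1$. Thus
$A'\cdot D'\leq2$. By Theorem \ref{thm2.3} (1) and (3), the curve $A'$
meets $D'$ transversally at two distinct smooth points. So $\mu$ is an
isomorphism near $A'$, and $A'$ gives a bubble. This is a contradiction.
\end{step}

\begin{step}
We write $2K_X+D=M+N$, where $M$ is the pull-back of $2K_Y+D_Y$. The
divisor $N=\sum n_BB$ is effective and exceptional over $Y$. Let $t$ be
the number of tips of $D$ which are $(-2)$-curves. In this step, we prove
that $-N^2\leq2t$.

For a component $B$ of $D$, we have
\begin{equation}\label{eq5.2}
(2K_X+D)\cdot B=-B^2+\beta_D(B)-4.
\end{equation}
Assume that $B^2<0$. By Theorem \ref{thm2.3} (2), this number is $-1$ if
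$B$ is a tip with $B^2=-2$, and it is nonnegative otherwise. Since
$N^2=(2K_X+D)\cdot N$, it suffices to prove that $n_B\leq2$ for every tip
$B$ which is exceptional over $Y$.

We have $N\leq2K_{X/Y'}+D-\mu^*B'$. Hence $n_B\leq1$ if $B$ is a curve on
$Y'$. Otherwise, let $q_1,\ldots,q_k$ be the sequence of infinitely near
points of $Y'$ whose last blow-up produces $B$. Let $m_j$ be the
multiplicity at $q_j$ of the strict transform of $B'$, and let
$\mathcal E_j$ be the total transform of the exceptional curve over $q_j$.
Then
\[
n_B\leq1+\sum_{j=1}^k(2-m_j)\operatorname{mult}_B\mathcal E_j.
\]
The exceptional locus over $Y$ has simple normal crossings at each stage,
so $m_1\geq\cdots\geq m_k\geq1$. Thus $n_B\leq2$ unless $k\geq2$ and
$m_{k-1}=1$. In the latter case, the strict transform of $B'$ is smooth at
$q_k$ and is transverse to the exceptional curve over $q_{k-1}$. Since
$q_k$ has to be blown up, a second exceptional curve over $Y$ passes
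through it. Then $B$ is not a tip.
\end{step}

\begin{step}
A twig whose tip is a $(-2)$-curve satisfies
$-(\Bk T)^2=g_{11}\geq\frac12$. By Theorem \ref{thm2.3} (4) and
\eqref{eq5.1},
\[
3\geq P^2=p-2-(\Bk D)^2\geq p-2+\tfrac12t,
\]
that is, $t\leq10-2p$. Since $M^2\geq0$, we also have
\[
3p+8-\rho=M^2+N^2\geq-2t.
\]
Therefore $\rho\leq28-p$.

Finally, $(2K_X+D)\cdot B\geq-1$ for every component $B$ of $D$. We saw
this when $B^2<0$, and otherwise it follows from pseudo-effectivity. The
sum of these numbers is $(2K_X+D)\cdot D=p+\rho-12\leq16$. Hence each of
them is bounded, and so is $B^2$ by \eqref{eq5.2}.
\end{step}
This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.3}]
Assume that $H^1(X,T_X(-\log D))\ne0$. By Theorem \ref{thm2.3} (5), the
divisor $2K_X+D$ is pseudo-effective. If $\rho\geq29$, then Proposition
\ref{prop5.1} gives a bubble. So Theorem \ref{thm4.1} applies under either
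assumption. Conversely, the surfaces in Theorem \ref{thm1.2} have
$h^1(X,T_X(-\log D))=1$ by Corollary \ref{cor3.3} and Theorem
\ref{thm4.1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1.4}]
Let $\mathcal G$ be the finite set of graphs given by Proposition
\ref{prop5.1}, and assume that the graph of $D$ is not in $\mathcal G$. By
the preceding argument, $H^1(X,T_X(-\log D))=0$ unless $U$ is as in
Theorem \ref{thm1.2}. For those surfaces, the Kuranishi space has positive
dimension and a one-dimensional tangent space. Hence it is a smooth curve.
\end{proof}

\section{Supplementary comments}\label{sec6}

We close the paper with two comments on the surfaces $U_{a,b}(E,\eta)$
with $(a,b)\neq(1,1)$.

\begin{say}
The weak form of Conjecture \ref{conj1.1} asserts that
$\chi(T_X(-\log D))=K_X\cdot(K_X+D)$ vanishes (see \cite{fz} and
\cite{palka}). Our surfaces satisfy it. Indeed, on the minimal resolution
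of $\overline V$, the curve $H$ is a $(-1)$-curve and the other ten
boundary components are $(-2)$-curves, while $K^2=0$. So $K\cdot(K+\Delta)
=-1$ for the reduced boundary $\Delta$. This number is unchanged by blowing
up nodes of $\Delta$, and it increases by one when the $(-1)$-curve $A$ is
removed from the boundary. Therefore
\[
h^1(X,T_X(-\log D))=h^2(X,T_X(-\log D))=1.
\]
By Theorem \ref{thm2.3} (5), we have $\kappa(K_X+\frac12D)\geq0$, although
$h^0(2K_X+D)=0$. Thus weak rigidity implies neither rigidity nor
negativity.
\end{say}

\begin{say}
The volumes $2-2/(ab)$ take infinitely many values, so Theorem
\ref{thm1.2} gives infinitely many different families. If $j(E)$ is
transcendental, then $U_{a,b}(E,\eta)$ cannot be defined over a number
field. In contrast, every surface in the classification of \cite{pelka} is
defined over a number field of degree at most four.
\end{say}

\begin{thebibliography}{KNS}

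\bibitem[Ar]{arakelov}
S.~Ju.~Arakelov, Families of algebraic curves with fixed degeneracies,
Math. USSR Izv. \textbf{5} (1971), 1277--1302.

\bibitem[ACG]{acg}
E.~Arbarello, M.~Cornalba, P.~A.~Griffiths, {\em Geometry of algebraic
curves. Volume II}, Grundlehren Math. Wiss. \textbf{268}, Springer, 2011.

\bibitem[FZ]{fz}
H.~Flenner, M.~Zaidenberg, $\mathbb Q$-acyclic surfaces and their
deformations, in {\em Classification of algebraic varieties (L'Aquila,
1992)}, Contemp. Math. \textbf{162}, Amer. Math. Soc., 1994, 143--208.

\bibitem[Fu]{fujita}
T.~Fujita, On the topology of non-complete algebraic surfaces, J. Fac.
Sci. Univ. Tokyo Sect. IA Math. \textbf{29} (1982), 503--566.

\bibitem[GM]{gm}
R.~V.~Gurjar, M.~Miyanishi, Affine lines on logarithmic
$\mathbb Q$-homology planes, Math. Ann. \textbf{294} (1992), 463--482.

\bibitem[GP]{gp}
R.~V.~Gurjar, C.~R.~Pradeep, $\mathbb Q$-homology planes are rational.
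III, Osaka J. Math. \textbf{36} (1999), 259--335.

\bibitem[Ii]{iitaka}
S.~Iitaka, {\em Algebraic geometry}, Grad. Texts in Math. \textbf{76},
Springer, 1982.

\bibitem[Ka]{kawamata}
Y.~Kawamata, On deformations of compactifiable complex manifolds, Math.
Ann. \textbf{235} (1978), 247--265.

\bibitem[KNS]{kns}
R.~Kobayashi, S.~Nakamura, F.~Sakai, A numerical characterization of ball
quotients for normal surfaces with branch loci, Proc. Japan Acad. Ser. A
Math. Sci. \textbf{65} (1989), 238--241.

\bibitem[KM]{km}
J.~Koll\'ar, S.~Mori, {\em Birational geometry of algebraic varieties},
Cambridge Tracts in Math. \textbf{134}, Cambridge Univ. Press, 1998.

\bibitem[Mi]{miyanishi}
M.~Miyanishi, {\em Open algebraic surfaces}, CRM Monogr. Ser. \textbf{12},
Amer. Math. Soc., 2001.

\bibitem[MT]{mt}
M.~Miyanishi, S.~Tsunoda, Absence of the affine lines on the homology
planes of general type, J. Math. Kyoto Univ. \textbf{32} (1992), 443--450.

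\bibitem[Pa]{palka}
K.~Palka, Cuspidal curves, minimal models and Zaidenberg's finiteness
conjecture, J. Reine Angew. Math. \textbf{747} (2019), 147--174.

\bibitem[Pe]{pelka}
T.~Pe{\l}ka, Smooth $\mathbb Q$-homology planes satisfying the Negativity
Conjecture, arXiv:2111.09778.

\bibitem[tDP]{tdp}
T.~tom Dieck, T.~Petrie, Homology planes and algebraic curves, Osaka J.
Math. \textbf{30} (1993), 855--886.

\end{thebibliography}

\end{document}
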